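\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\allowdisplaybreaks

\begin{document}

\title[$Q$-curvatures on manifolds with corners]
{$Q$-curvatures and conformally covariant operators on manifolds with corners}
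\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{$Q$-curvature, manifolds with corners, Gauss-Bonnet formula,
conformally covariant operators, Poincar\'e-Einstein metrics, minimal
hypersurfaces, renormalized volume}

\subjclass[2020]{Primary 53C18; Secondary 53C25, 53C42, 53C65, 58J70}

\begin{abstract}
We construct $Q$-curvatures on the faces of Riemannian manifolds with corners,
in all dimensions and all codimensions. Under conformal changes of the metric
each of them transforms linearly, by a conformally covariant differential
operator which maps functions on the manifold to functions on the face.
Together with pointwise conformal invariants, they integrate to the Euler
characteristic. Beyond surfaces, a formula of this kind with corner terms was
known only for corners of codimension two in dimension four. The construction
rests on a formula which expresses the Euler characteristic as a sum of
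residues of curvature integrals over the faces of an asymptotically hyperbolic
collar. As applications, we obtain a volume formula for Einstein manifolds with
minimal boundary hypersurfaces, and we extend the Gursky-McKeown-Tyrrell
formula for the renormalized volume of minimally bounded regions to all even
dimensions.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

Branson's critical $Q$-curvature owes its place in conformal differential
geometry to two properties which it shares with the Gauss curvature. Let
$(M,g)$ be a Riemannian manifold of even dimension $n$. First, $Q$ obeys the
linear transformation law
\begin{equation}\label{branson}
   e^{n\sigma} Q(e^{2\sigma}g) = Q(g) + P(g)\sigma, \quad \sigma \in C^\infty(M),
\end{equation}
where $P = (-\Delta)^{n/2} + \cdots$ is the critical GJMS-operator
\cite{Branson, GJMS}. Second, on closed manifolds a constant multiple of $Q$
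plus a pointwise conformal invariant integrates to the Euler characteristic
\cite{Alexakis}. The Pfaffian has the second property, but for $n>2$ it lacks
the first.

On a surface with corners, both properties persist on all strata. The Gauss
curvature and the geodesic curvature transform linearly, the exterior angles
are invariant, and the three contributions add up to $2\pi\chi$. In higher
dimensions, Allendoerfer and Weil \cite{AW} expressed $\chi(M)$ as a sum of
curvature integrals over all faces of $M$, but their integrands transform
non-linearly. This raises the problem of finding a Gauss-Bonnet formula in
which {\em every} face contributes a curvature with a transformation law like
\eqref{branson}.

In dimension four, the problem was solved by Chang and Qing \cite{CQ} for
smooth boundaries and by McKeown \cite{McKeown} for corners of codimension two.
The latter result led to curvature prescription problems with corners
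\cite{CLMNY} and to a formula for the renormalized volume of regions bounded by
minimal hypersurfaces \cite{GMT}. In higher dimensions, the results known to us
concern smooth boundaries. Case and Luo \cite{CL} constructed boundary
operators for the GJMS-operator of order six. Gover and Peterson \cite{GP}
found boundary curvatures with linear transformation laws in all even
dimensions. Gover and Waldron \cite{GW-vol} found a boundary term which makes
the total $Q$-curvature conformally invariant. We know of no corner curvature
with the required properties in dimension $n>4$ or in codimension greater than
two.

In the present paper, we solve the problem in all dimensions and for corners of
all codimensions. Let $M$ be a compact manifold with corners of dimension $n$
with boundary hypersurfaces $H_1,\dots,H_N$. Its faces are
$$
   M_I = \bigcap_{i \in I} H_i, \quad I \subset \{1,\dots,N\}, \qquad M_\emptyset = M.
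$$
Throughout, $\ell = n-|I|$ denotes the dimension of the face under discussion.
The outward normals of the $H_i$, $i \in I$, span a cone $C_I$ in each normal
space of $M_I$. The {\em exterior angle} $\gamma_I \in C^\infty(M_I)$ is the
standard Gaussian measure of this cone. Thus $\gamma_\emptyset=1$,
$\gamma_{\{i\}}=\frac12$ and $\gamma_{\{i,j\}} = (\pi-\vartheta)/2\pi$, where
$\vartheta$ is the dihedral angle. The angles are allowed to vary along the
faces. We set
\begin{equation}\label{constants}
   \kappa_{2m} = \frac{2}{(4\pi)^m (m-1)!} \;\; (m \ge 1), \qquad
   c_{2m} = \frac{(-1)^m m!}{\pi^m}, \quad c_{2m+1} = 0 \;\; (m \ge 0).
\end{equation}

Our main result reads as follows.

\begin{thm}\label{main} Assume that $n \ge 2$. The faces $M_I$ carry natural
scalars $Q_I(g)$, $W_I(g)$ and natural linear differential operators
$$
   P_I(g): C^\infty(M) \to C^\infty(M_I), \qquad P_I(g)1 = 0,
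$$
all of weight $\ell$, with the following properties.
\begin{itemize}
\item[(1)] For $\hat g = e^{2\sigma}g$ we have
\begin{equation}\label{laws}
\begin{gathered}
   e^{\ell\sigma} Q_I(\hat g) = Q_I(g) + P_I(g)\sigma, \\
   e^{\ell\sigma} P_I(\hat g) = P_I(g), \qquad e^{\ell\sigma} W_I(\hat g) = W_I(g).
\end{gathered}
\end{equation}
\item[(2)] The Euler characteristic is given by
\begin{equation}\label{GB}
   \chi(M) = \sum_I \int_{M_I} \big( Q_I(g) + W_I(g) \big).
\end{equation}
\item[(3)] For even $n$ we have $Q_\emptyset = \kappa_n Q$ and $P_\emptyset =
\kappa_n P$. For odd $n$, the quantities $Q_\emptyset$, $P_\emptyset$ and
$W_\emptyset$ vanish. At vertices, $Q_I = \gamma_I$, and $P_I$ and $W_I$
vanish.
\item[(4)] For $0<\ell<n$, the order of $P_I$ is exactly $\ell$. If $\ell$ is
even, its principal part equals $\kappa_\ell \gamma_I (-\Delta_{M_I})^{\ell/2}$,
up to terms which contain normal derivatives.
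\end{itemize}
\end{thm}

Here naturality means that the quantities are given by universal local formulas
in the metric and the hypersurfaces $H_i$, $i \in I$, and the weight counts
derivatives (Section \ref{notation}). They are defined by the explicit
recursion in Definition \ref{recursion}. We do not claim uniqueness: for
instance, a pointwise conformal invariant can be moved from $W_I$ to $Q_I$. By
\eqref{laws} and \eqref{GB}, the total $Q$-curvature $\sum_I \int Q_I$ is
conformally invariant, and
\begin{equation}\label{green}
   \sum_I \int_{M_I} P_I u = 0 \quad \mbox{for all $u \in C^\infty(M)$}.
\end{equation}
For $n=4$ we recover the principal parts of the operators of Chang-Qing and
McKeown. Example \ref{ex6} displays the principal part of the new fourth-order
corner operator in dimension six.

The proof takes place in one dimension higher. We regard $M$ as the part at
infinity of a region $Y$ in an asymptotically hyperbolic manifold with metric
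$g_+$. The walls of $Y$ meet infinity orthogonally, and its faces $Y_I$ end on
the faces $M_I$. We call this a {\em collar} of $M$ (Definition \ref{collar}).
The integral of a smooth function $f$ over $Y_I$ generally diverges, and
$\Res_I f$ denotes the coefficient of its logarithmic divergence.

\begin{thm}\label{residue} For every collar of $M$ we have
$$
   \chi(M) = \sum_I \Res_I f_I,
$$
where $f_I \in C^\infty(Y_I)$ is defined by
\begin{equation}\label{f-def}
   f_I = (2\pi)^{-\frac n2} \sum_{0 \le 2j \le \ell} \frac{(-2)^j j!}{(2j+1)!}
   \int_{C_I} e^{-|\xi|^2/2} \Tr \big( \theta^{2j+1} \exp (A_\xi + K) \big) \, d\xi.
\end{equation}
\end{thm}

In \eqref{f-def}, $C_I$ is the outward normal cone of $Y_I$, $\theta$ is the
identity of $TY_I$, and $A_\xi = (\nabla \xi)^\top$ is the shape operator. The
tensor $K$ is the curvature of $g_+$ minus the curvature tensor of constant
curvature $-1$, restricted to $TY_I$. These are multiplied as double forms, and
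$\Tr$ is the coefficient of $\theta^{\ell+1}/(\ell+1)!$ (Section \ref{MQ}).

We give two applications. The first extends the classical relation between the
volumes and the angles of a spherical or hyperbolic polytope to Einstein
metrics.

\begin{thm}\label{einstein} Assume that $\Ric(g) = (n-1)\lambda g$ for some
$\lambda \in \R$ and that all $H_i$ are minimal. Then
\begin{equation}\label{GB-einstein}
   \chi(M) = \sum_{I:\; \ell \text{ even}} \frac{2\lambda^{\ell/2}}{\vol(S^\ell)} \int_{M_I} \gamma_I
   + \sum_I \int_{M_I} W_I.
\end{equation}
\end{thm}

The second concerns the renormalized volume $V(D)$ of a region $D$ in a
conformally compact Einstein manifold. The definition of $V(D)$ and the
standard regularity assumptions at infinity are recalled in Section
\ref{renvol}. We write $W_\Sigma$ for the invariant $W_I$ of a boundary
hypersurface $\Sigma$.

\begin{thm}\label{volume} Let $(Z,g)$ be a conformally compact manifold of even
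dimension $n \ge 4$ with $\Ric(g) = -(n-1)g$. Let $D$ be a region which is
bounded by a minimal hypersurface $\Sigma$ with boundary $\Gamma$ at infinity.
Then
\begin{equation}\label{GB-volume}
   \chi(D) - \frac14 \chi(\Gamma) = \frac{2(-1)^{n/2}}{\vol(S^n)} V(D)
   + \int_D W_\emptyset + \int_\Sigma W_\Sigma,
\end{equation}
and both integrals converge absolutely.
\end{thm}

For $n=4$, a formula of this form is due to Gursky, McKeown and Tyrrell
\cite{GMT}. For $\Sigma = \emptyset$, such formulas were proved by Anderson
\cite{Anderson} in dimension four and by Chang, Qing and Yang \cite{CQY} in
general. Case, Khaitan, Lin, Tyrrell and Yuan made them explicit \cite{CKLTY1}
and found an analog for the renormalized area of minimal submanifolds
\cite{CKLTY2}. Their paper \cite{CKLTY1} also contains a formula of the form
\eqref{GB-einstein} for closed manifolds.

Several ingredients of the proofs are known. Gover and Waldron \cite{GW-vol}
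used the volume anomaly of a region with one minimal wall, and Fefferman and
Graham \cite{FG-Q} derived $Q$ from the equation $\Delta U = -n$. The use of
products of shifted Laplacians to improve the order of vanishing belongs to the
boundary calculus of \cite{GW-calc}; an ambient version appears in
\cite{CKLTY1}. For closed $M$, Theorem \ref{residue} corresponds to the fact
that the holographic anomaly of Chern-Simons gravity is the Euler density
\cite{BST}. What is new here is the residue formula in the presence of corners,
together with a descent through the faces which keeps the dependence on $U$
affine, even for variable angles.

The paper is organized as follows. Section \ref{prelim} introduces collars,
residues, and the special collars which are determined by the conformal class.
In Section \ref{euler}, we prove Theorem \ref{residue} by deforming a
Mathai-Quillen form. Section \ref{construction} contains the construction of
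the $Q$-curvatures, the proof of Theorem \ref{main} and low-order examples. In
Section \ref{applications}, we prove Theorems \ref{einstein} and \ref{volume}.

\section{Preliminaries}\label{prelim}

In this section, we fix conventions and collect the facts on asymptotically
hyperbolic metrics which will be needed.

\subsection{Notation}\label{notation}

By a compact manifold with corners we mean a compact subset
$$
   M = \{x_1 \ge 0, \dots, x_N \ge 0\}
$$
of an $n$-manifold $\tilde M$, where the $x_i$ are smooth functions, $H_i = M
\cap \{x_i=0\}$, and the differentials $dx_i$, $i \in I$, are linearly
independent along $M_I$. Metrics and functions on $M$ are smoothly extended to
$\tilde M$, which we shrink when necessary. We do not assume orientability.
Functions are integrated against Riemannian densities, and $\Delta = \dv \grad$
is the non-positive Laplacian.

Local coordinates near a point of $M_I$ are {\em adapted} if the first $|I|$ of
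them are the functions $x_i$, $i \in I$, up to positive factors. A scalar on
$M_I$ is {\em natural of weight} $k$ if, in all adapted coordinates, it is
given by the same polynomial in the derivatives of the $g_{ab}$, the
coefficients are smooth functions of the $g_{ab}$, and each monomial contains
$k$ derivatives. Natural operators are defined in the same way, counting also
the derivatives of the argument.

\subsection{Collars and residues}\label{collars}

\begin{defn}\label{collar} A {\em collar} of $(M,g)$ consists of a metric
$$
   g_+ = r^{-2} (dr^2 + g_r), \qquad g_r = g + O(r^2),
$$
on $\tilde M \times (0,r_0]$ and of functions $y_i = x_i + O(r^2)$. Here $g_r$
and $y_i$ are smooth up to $r=0$. We set
$$
   Y = \{y_1 \ge 0,\dots,y_N \ge 0\} \subset \tilde M \times [0,r_0], \qquad
   Y_I = Y \cap \{y_i = 0, \; i \in I\}.
$$
The hypersurfaces $Y_{\{i\}}$ are the {\em walls}.
\end{defn}

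We take $r_0$ so small that $r: Y_I \to [0,r_0]$ is a fibration with fibre
$M_I$. Tensors will be measured in the frame $r\partial_r, r\partial_1, \dots,
r\partial_n$. Thus a tensor is called {\em smooth} if its components in this
frame are smooth up to $r=0$, and it is $O(r^j)$ if it is $r^j$ times a smooth
tensor. Let $E_0 = r\partial_r = \grad \log r$. Let $\nu_i$ be the outward unit
normal of the $i$-th wall. For $i \in I$, let $\mu_{I,i}$ be the outward unit
normal of $Y_I$ inside $Y_{I \setminus i}$. All these vector fields are smooth.
The exterior angle of $Y_I$ is a smooth function of the Gram matrix of the
$\nu_i$. It extends the exterior angle of $M_I$ and is also denoted by
$\gamma_I$. On $Y_I$, the symbols $\grad$, $\dv$ and $\Delta$ refer to the
metric induced by $g_+$.

\begin{lem}\label{asymptotics} Let $\nu$ be a smooth normal field of $Y_I$ and
$\varphi \in C^\infty(Y_I)$. Then
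\begin{equation}\label{decay}
   \langle \nu, E_0 \rangle = O(r), \quad A_\nu = O(r), \quad K = O(r^2), \quad \grad \varphi = O(r),
\end{equation}
and on $Y_I$ we have
\begin{equation}\label{indicial}
   \Delta (r^j \varphi) = -j(\ell-j) r^j \varphi + O(r^{j+1}), \qquad \Delta \log r = -\ell + O(r).
\end{equation}
\end{lem}

\begin{proof} The first relation follows from $\partial_r y_i = O(r)$, since
$\nu$ is a smooth linear combination of the $\nu_i$, $i \in I$. Let bars refer
to the metric $dr^2+g_r$, and write $\nu = r\bar\nu$. Then $A_\nu = r\bar
A_{\bar\nu} - \langle \nu,E_0 \rangle \theta$. In orthonormal frames, $K$ is the
sum of $r^2$ times the curvature of $dr^2+g_r$ and of $r$ times an expression
which is linear in $\bar\nabla dr = \frac12 \partial_r g_r$. This proves the
next two relations. The last relation in \eqref{decay} is clear. Finally,
\eqref{indicial} follows from $\Delta = r^2 \bar\Delta - (\ell-1) r\,
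\overline{\grad}\, r$, since the restriction of $dr$ to $Y_I$ has length one at
$r=0$.
\end{proof}

For $f \in C^\infty(Y_I)$, the integral of $f$ over $Y_I \cap \{r \ge \eps\}$
is the sum of a polynomial in $\eps^{-1}$, a multiple of $\log(1/\eps)$ and a
bounded function. We define $\Res_I f$ as the coefficient of $\log(1/\eps)$. If
$f=O(r^\ell)$, we set $[f]_\ell = (r^{-\ell}f)|_{r=0}$. In that case,
\begin{equation}\label{res-leading}
   \Res_I f = \int_{M_I} [f]_\ell.
\end{equation}

\begin{lem}\label{stokes} For each $I$, let $V_I$ be a smooth vector field
tangent to $Y_I$. Then
$$
   \sum_I \Res_I \Big( \dv V_I - \sum_{i \in I} \langle V_{I \setminus i}, \mu_{I,i} \rangle \Big) = 0.
$$
\end{lem}

\begin{proof} We apply the divergence theorem on $Y_I \cap \{r \ge \eps\}$. The
flux through $r=r_0$ is constant, and the flux through $r=\eps$ is
$\eps^{-\ell}$ times a smooth function of $\eps$. Neither contains a logarithm.
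Hence
$$
   \Res_I \dv V_I = \sum_{j \notin I} \Res_{I \cup j} \langle V_I, \mu_{I \cup j,j} \rangle.
$$
Now sum over $I$.
\end{proof}

\subsection{Fillings}\label{fillings}

\begin{defn}\label{filling} A {\em filling} of $(M,g)$ is a collar together
with a function $U$, such that $U-\log r$ is smooth and vanishes at $r=0$, and
\begin{itemize}
\item[(F1)] $\Ric(g_+) + ng_+ = O(r^n)$ and $\scal(g_+) + n(n+1) = O(r^{n+1})$,
\item[(F2)] the mean curvature of each wall is $O(r^n)$,
\item[(F3)] $\Delta U + n = O(r^n)$ on $Y$.
\end{itemize}
These conditions are imposed only on the Taylor series at the points of $M$.
\end{defn}

\begin{prop}\label{formal} Fillings exist. In adapted coordinates, the
following Taylor coefficients with respect to $r$ are the same for all
fillings:
\begin{itemize}
\item those of $g_r$ of order $<n$, and the trace of the one of order $n$,
\item those of order $\le n$ of the functions which describe the walls as graphs,
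\item those of $U-\log r$ of order $<n$.
\end{itemize}
They are universal polynomials in the derivatives of the $g_{ab}$ whose
coefficients are smooth functions of the $g_{ab}$.
\end{prop}

The three parts are due to Fefferman and Graham \cite{FG-book} (see also
\cite[Section 2]{Graham}), to Graham and Witten \cite[Section 2]{GrW}, and to
Fefferman and Graham \cite[Section 3]{FG-Q}. In each case one solves for the
coefficient of relative order $j$ by dividing by a factor which vanishes only
at $j=n$. For instance, this factor is $(j+1)(j-n)$ for a normal displacement
of a wall of $g_+$-length $r^j$, and it is $j(j-n)$ for $U$. Adding $r^n k$ to
$g_r$ changes the scalar curvature by $n (\tr k) r^n + O(r^{n+1})$, so that the
second condition in (F1) fixes the trace.

Similarly, \eqref{indicial} shows that each $u \in C^\infty(M)$ has a smooth
extension $\tilde u$ with $\Delta \tilde u = O(r^n)$. It is unique modulo $r^n$.

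\begin{lem}\label{change} Let $(g_+,Y,U)$ be a filling of $(M,g)$, and let
$\hat g = e^{2\sigma} g$. Then $(g_+,Y,U+\tilde\sigma)$ is a filling of
$(M,\hat g)$ with respect to another product decomposition, whose defining
function satisfies $\hat r = e^{\sigma} r + O(r^3)$.
\end{lem}

\begin{proof} By \cite[Lemma 2.1]{Graham}, there is a function $\hat r =
e^\omega r$ with $\omega|_{r=0} = \sigma$ and $|d\hat r|=1$ for the metric
$\hat r^2 g_+$. This equation reads $2\partial_r \omega + r|d\omega|^2 = 0$,
where the norm refers to $dr^2+g_r$. Hence $\omega = \sigma + O(r^2)$. The
gradient flow of $\hat r$ puts $g_+$ into the form $\hat r^{-2}(d\hat r^2 +
\hat g_{\hat r})$ with $\hat g_0 = \hat g$. Since $\partial_r\omega=0$ at
$r=0$, the boundary remains totally geodesic. Since $\partial_{\hat r}$ is
proportional to $\partial_r$ at $r=0$, we also have $y_i = x_i + O(\hat r^2)$.
So we obtain a collar. The function $U+\tilde\sigma-\log \hat r$ is smooth and
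vanishes at $r=0$. The conditions (F1)--(F3) do not refer to the product
decomposition.
\end{proof}

\section{The Euler characteristic as a residue}\label{euler}

In this section, we prove Theorem \ref{residue}. We show that the functions
$f_I$ are fibre integrals of a closed form. A deformation which does not affect
the residue then turns this form into the integrand of Allendoerfer and Weil.

\subsection{The Mathai-Quillen form}\label{MQ}

Let $E \to B$ be a real or complex vector bundle of rank $p$ with a
non-degenerate symmetric bilinear form and a compatible connection $\nabla$ of
curvature $R$. We multiply sections of $\Lambda T^*B \otimes \Lambda E$ by the
rule
$$
   (\alpha \otimes a)(\beta \otimes b) = (\alpha \wedge \beta) \otimes (a \wedge b).
$$
The elements of bidegrees $(j,j)$ form a commutative algebra. In an orthonormal
frame $e_a$, we set
$$
   \bR = \frac12 \sum_{a,b} \langle e_a, Re_b \rangle \otimes e_a \wedge e_b.
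$$
For the tangent bundle of the unit sphere this gives $\bR = \frac12 \theta^2$.
Hence $K = \bR(g_+) + \frac12 \theta^2$. Let $\cB$ denote the coefficient of
$e_1 \wedge \dots \wedge e_p$. For a section $v$ of $E$, Mathai and Quillen
\cite{MQ} define the $p$-form
$$
   \Theta(\nabla,v) = (2\pi)^{-p/2} \, \cB \exp \big( -\tfrac12 \langle v,v \rangle + \nabla v + \bR \big)
$$
with values in the orientation line of $E$. We recall why it is closed, since
we need the complex case.

\begin{lem}\label{closed} The form $\Theta(\nabla,v)$ is closed.
\end{lem}

\begin{proof} Let $\iota_v$ be the contraction with $v$ on $\Lambda E$, and set
$\mathcal D = \nabla + \iota_v$. For elements $x$, $y$ of the above commutative
algebra we have $\mathcal D(xy) = (\mathcal Dx)y + (\mathcal Dy)x$. Let $x$ be
the exponent in the definition of $\Theta$. The identities $\nabla^2 v = Rv =
-\iota_v \bR$ and $\nabla \bR = 0$ give $\mathcal Dx=0$. Hence $\mathcal D \exp
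x = 0$. It remains to use $\cB \iota_v = 0$ and $\cB\nabla = d\cB$.
\end{proof}

We integrate $\Theta$ over the normal cycle
$$
   \cN(M) = \{ (x,a) \in M \times [0,\infty)^N \,|\, a_i x_i = 0 \mbox{ for all } i \}
   = \bigcup_I M_I \times [0,\infty)^I.
$$
Replacing the coordinates $x_i$ by $x_i-a_i$ gives piecewise smooth charts.
They turn $\cN(M)$ into an $n$-manifold without boundary and identify its
orientation line with that of $M$. In particular, the common boundaries of the
pieces cancel in Stokes' theorem. Let $\xi = \sum_i a_i \nu_i$, where for the
moment $\nu_i$ is the outward unit normal of $H_i$. The Gauss-Bonnet formula of
Allendoerfer and Weil \cite{AW} takes the form
\begin{equation}\label{AW}
   \int_{\cN(M)} \Theta(\nabla^g,\xi) = \chi(M).
\end{equation}
Their integrands arise by integrating along the rays of the normal cones.
Equivalently, \eqref{AW} is the Poincar\'e-Hopf theorem: $\Theta$ is the
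pull-back of a Thom form, and $\xi$ points outwards on $\cN(M)$, which is $M$
with an exterior collar attached.

The normal cycle $\cN(Y)$ and the section $\xi$ over it are defined in the same
way, using the walls of $Y$.

\subsection{A connection on the collar}\label{connection}

Over $\{r>0\}$, we consider the bundle
$$
   E = (TY \oplus \R S) \otimes \C
$$
of rank $n+2$. We extend $g_+$ to a complex bilinear form for which $S$ is a
unit vector orthogonal to $TY$. Let $\nabla^+$ be the Levi-Civita connection of
$g_+$. The formulas
\begin{equation}\label{nabla1}
   \nabla^1_X X' = \nabla^+_X X' - \ii \langle X,X' \rangle S, \qquad \nabla^1_X S = \ii X
\end{equation}
define a compatible connection on $E$. Its curvature annihilates $S$, and
$$
   R^1(X,X')X'' = R^+(X,X')X'' + \langle X',X'' \rangle X - \langle X,X'' \rangle X'.
$$
In other words, $\bR^1 = K$.

The map $r (g^{-1}g_r)^{-1/2}$ identifies the pull-back of $(T\tilde M,g)$
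isometrically with the orthogonal complement of $E_0$ in $TY$. We define a
second compatible connection $\nabla^0$ on $E$ as the pull-back of $\nabla^g$
on this complement, together with
$$
   \nabla^0 E_0 = -\ii \frac{dr}{r} S, \qquad \nabla^0 S = \ii \frac{dr}{r} E_0.
$$
Let $E_1,\dots,E_n$ correspond to a local $g$-orthonormal frame of $T\tilde M$.

\begin{lem}\label{regular} With respect to the frame
$$
   E_1, \dots, E_n, \quad Z_+ = r^{-1}(E_0 - \ii S), \quad Z_- = r(E_0 + \ii S),
$$
the connection forms of $\nabla^0$ and $\nabla^1$ extend smoothly to $r=0$ as
ordinary differential forms. The same holds for the components of $\nu_i$ and
of $\langle \nu_i,E_0 \rangle E_0$. The bilinear form and the volume element of
$E$ have constant components.
\end{lem}

\begin{proof} The sections $Z_\pm$ are null and $\nabla^0$-parallel. Moreover,
$\langle Z_+,Z_- \rangle = 2$ and $Z_+ \wedge Z_- = 2\ii E_0 \wedge S$. This
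proves the last claim and the claim for $\nabla^0$. The section
\begin{equation}\label{rE}
   rE_0 = \tfrac12 (r^2 Z_+ + Z_-)
\end{equation}
has smooth components. Since $\langle \nu_i,E_0 \rangle = O(r)$, the claim on
the normals follows.

Let $\omega_{ba}$ and $\beta_a = \omega_{0a}$ be the connection forms of
$dr^2+g_r$ in the orthonormal frame $\partial_r, r^{-1}E_a$, and let $dr,
\eta_a$ be the dual frame. These forms are smooth in the ordinary sense. So are
the forms $r^{-1}\beta_a$, because $\partial_r g_r$ vanishes at $r=0$. The
conformal transformation law of the Levi-Civita connection gives
$$
   \nabla^+ E_a = \sum_b \omega_{ba} E_b + (r^{-1}\eta_a + \beta_a) E_0, \qquad
   \nabla^+ E_0 = -\sum_a (r^{-1}\eta_a + \beta_a) E_a.
$$
Inserting this into \eqref{nabla1}, we find
\begin{gather*}
   \nabla^1 E_a = \sum_b \omega_{ba} E_b + \eta_a Z_+ + (r^{-1}\beta_a) \, rE_0, \\
   \nabla^1 Z_+ = -\sum_a r^{-1}\beta_a E_a, \qquad
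   \nabla^1 Z_- = -\sum_a (2\eta_a + r\beta_a) E_a.
\end{gather*}
By \eqref{rE}, all coefficients are smooth.
\end{proof}

\subsection{Proof of Theorem \ref{residue}}

For $0 \le \tau \le 1$ and $t \ge 0$, we set
$$
   \nabla^\tau = (1-\tau)\nabla^0 + \tau \nabla^1, \qquad
   \xi^\tau = \xi - (1-\tau) \langle \xi,E_0 \rangle E_0, \qquad v = \xi^\tau + tS.
$$
The connection $d\tau\,\partial_\tau + \nabla^\tau$ and the section $v$ define
a closed $(n+2)$-form $\Theta$ on the $(n+3)$-dimensional space
$$
   [0,1]_\tau \times \big( \cN(Y) \cap \{r \ge \eps\} \big) \times [0,\infty)_t.
$$
The section $v$ is real. If $r_0$ is small, then $\langle v,v \rangle \ge t^2 +
c|a|^2$ for some $c>0$. Thus the coefficients of $\Theta$ are polynomials in
$(a,t)$ times a Gaussian. Stokes' theorem applies, and integration in $(a,t)$
preserves smoothness in the remaining variables. We determine the coefficient
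of $\log(1/\eps)$ on each part of the boundary.

{\em The parts $r=r_0$ and $r=\eps$.} The first contribution is constant. The
second is a negative power of $\eps$ times a smooth function of $\eps$. Neither
contains a logarithm.

{\em The part $t=0$.} Here $v=\xi^\tau$. By Lemma \ref{regular}, the form
$\Theta$ extends smoothly to $r=0$. Hence this contribution is bounded.

{\em The part $\tau=0$.} The connection $\nabla^0$ is a direct sum, and it is
flat on the span of $E_0$ and $S$. Since $\nabla^0(tS) = \ii t \, r^{-1} dr
\otimes E_0 + dt \otimes S$, we obtain
$$
   \Theta = \Theta(\nabla^g,\xi^0) \wedge \frac{\ii}{2\pi} \, t e^{-t^2/2} \, \frac{dr}{r} \wedge dt.
$$
The integral of $\Theta(\nabla^g,\xi^0)$ over a level set of $r$ in $\cN(Y)$ is
smooth in $r$. By \eqref{AW}, it equals $\chi(M)$ at $r=0$. So the coefficient
of $\log(1/\eps)$ is $\ii\chi(M)/2\pi$.

{\em The part $\tau=1$.} On the piece over $Y_I$, the section $\xi$ is normal
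to $Y_I$. Therefore
$$
   \nabla^1 v = \sum_{i \in I} da_i \otimes \nu_i + dt \otimes S
   + \sum_{i \in I} a_i \nabla^+ \nu_i + \ii t \theta.
$$
A term of top degree contains $dt$ and all $da_i$. Hence it contains $S$ and
all $\nu_i$, and the remaining factors may be projected to $TY_I$. It follows
that $\Theta$ is the density
$$
   (2\pi)^{-\frac n2 - 1} e^{-(t^2+|\xi|^2)/2} \Tr \exp (\ii t\theta + A_\xi + K) \, d\xi \, dt \, d\vol_{Y_I}.
$$
Only the odd powers of $\ii t\theta$ contribute to its imaginary part. Since
$\int_0^\infty t^{2j+1} e^{-t^2/2} dt = 2^j j!$, the imaginary part of the
integral over $\xi$ and $t$ equals $f_I/2\pi$.

By Stokes' theorem, the coefficients of $\log(1/\eps)$ for $\tau=0$ and
$\tau=1$ coincide. Taking imaginary parts proves the theorem. \hfill $\square$

\smallskip

We record one property of the integrands. A term of \eqref{f-def} without
factors $A_\xi$ or $K$ occurs only for $2j=\ell$, and it equals $c_\ell
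\gamma_I$. Hence \eqref{decay} implies
\begin{equation}\label{f-leading}
   f_I = c_\ell \gamma_I + O(r).
\end{equation}

\section{$Q$-curvatures on the faces}\label{construction}

In this section, we add divergences to the functions $f_I$ until they vanish to
order $\ell$. The boundary terms which arise are passed on to the next smaller
faces. The leading coefficients of the resulting functions are the curvatures
in Theorem \ref{main}.

\subsection{The recursion}\label{rec}

We fix a filling of $(M,g)$. On $Y_I$, we define polynomials $L_I$ and $T_I$ in
the Laplacian by
\begin{equation}\label{LT}
   L_I = \prod_{j=1}^{\ell-1} \Big( 1 + \frac{\Delta}{j(\ell-j)} \Big) = 1 + \Delta T_I.
\end{equation}
For $\ell \le 1$, this means $L_I=1$ and $T_I=0$. Let $b_\ell = c_\ell/\ell$
for $\ell \ge 1$, and let $b_0=0$.

\begin{defn}\label{recursion} By induction on $|I|$, we define smooth functions
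$q_I$, $w_I$ and smooth vector fields $V_I$, $X_I$ on $Y_I$ through
\begin{align*}
   q_I & = c_\ell \gamma_I + b_\ell \dv (\gamma_I \grad U)
   - \sum_{i \in I} \langle V_{I \setminus i}, \mu_{I,i} \rangle, \\
   V_I & = b_\ell \gamma_I \grad U + \grad T_I q_I
\end{align*}
and
$$
   w_I = f_I - c_\ell \gamma_I - \sum_{i \in I} \langle X_{I \setminus i}, \mu_{I,i} \rangle,
   \qquad X_I = \grad T_I w_I.
$$
\end{defn}

The functions $w_I$ depend only on $g_+$ and $Y$. The functions $q_I$ also
depend on $U$, and this dependence is {\em affine}. Therefore
\begin{equation}\label{affine}
   p_I(u) = q_I(U+\tilde u) - q_I(U), \quad u \in C^\infty(M),
\end{equation}
is linear in $\tilde u$ and independent of $U$.

\begin{lem}\label{vanishing} The functions $L_I q_I$, $L_I p_I(u)$ and $L_I
w_I$ are $O(r^\ell)$. For $\ell=0$, their values at $r=0$ are $\gamma_I$, $0$
and $0$, respectively.
\end{lem}

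\begin{proof} The field $\mu_{I,i}$ is normal to $Y_I$, and $U-\log r$ is
smooth. By \eqref{decay}, the sums over $i$ in Definition \ref{recursion} are
therefore $O(r)$. Together with \eqref{f-leading}, this gives $w_I=O(r)$ and
settles the case $\ell=0$. For $\ell \ge 1$, Lemma \ref{asymptotics} yields
$$
   \dv(\gamma_I \grad U) = \gamma_I \Delta U + \langle \grad \gamma_I, \grad U \rangle = -\ell \gamma_I + O(r).
$$
Hence $q_I = O(r)$. The same argument applies to $U+\tilde u$, so that $p_I(u)
= O(r)$. By \eqref{indicial}, the $j$-th factor in \eqref{LT} maps $O(r^j)$ to
$O(r^{j+1})$. Thus $L_I$ maps $O(r)$ to $O(r^\ell)$.
\end{proof}

\begin{defn}\label{QPW} We set
$$
   Q_I = [L_I q_I]_\ell, \qquad P_I u = [L_I p_I(u)]_\ell, \qquad W_I = [L_I w_I]_\ell.
$$
\end{defn}

\begin{prop}\label{totals} We have
$$
   \sum_I \int_{M_I} Q_I = \sum_I c_\ell \Res_I \gamma_I, \qquad
   \sum_I \int_{M_I} W_I = \sum_I \Res_I (f_I - c_\ell \gamma_I).
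$$
\end{prop}

\begin{proof} By \eqref{LT} and Definition \ref{recursion},
\begin{align}
   L_I q_I & = c_\ell \gamma_I + \dv V_I - \sum_{i \in I} \langle V_{I \setminus i}, \mu_{I,i} \rangle, \label{Lq} \\
   L_I w_I & = f_I - c_\ell \gamma_I + \dv X_I - \sum_{i \in I} \langle X_{I \setminus i}, \mu_{I,i} \rangle. \notag
\end{align}
Now apply Lemma \ref{stokes} and \eqref{res-leading}.
\end{proof}

\subsection{Independence of the filling}\label{independence}

\begin{prop}\label{natural} $Q_I$, $P_I u$ and $W_I$ depend neither on the
filling nor on the choice of $\tilde u$. In adapted coordinates, they are
universal polynomials in the derivatives of the $g_{ab}$ and of $u$ whose
coefficients are smooth functions of the $g_{ab}$.
\end{prop}

\begin{proof} We argue with Taylor series at a point of $M_I$.

Assume first that $I \ne \emptyset$. Choose adapted coordinates and write the
walls with $i \in I$ as graphs $x_i = u_i$. Replacing $x_i$ by $x_i-u_i$ gives
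coordinates on the collar in which all $Y_J$, $J \subset I$, lie in coordinate
subspaces. By Proposition \ref{formal}, the $u_i$ are determined modulo
$r^{n+1}$. Consequently, in the new coordinates, the components of $r^2g_+$ and
the functions $U-\log r$ and $\tilde u$ are determined modulo $r^n$. All
functions in Definition \ref{recursion} are obtained from these by restricting
to coordinate subspaces, applying the vector fields $r\partial_r$ and
$r\partial_a$, and forming polynomials whose coefficients are smooth functions
of the components of $r^2g_+$. These operations preserve congruences modulo
$r^n$. Since $\ell<n$, the coefficients of $r^\ell$ are determined and have the
asserted form.

Now let $I=\emptyset$. By (F3), the function
\begin{equation}\label{q-top}
   q_\emptyset = b_n (\Delta U + n)
\end{equation}
is $O(r^n)$. Since $\Delta$ maps $O(r^n)$ to $O(r^{n+1})$, we have $Q_\emptyset
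= [q_\emptyset]_n$, and this does not change if $U$ is altered by $O(r^n)$.
Adding $r^n k$ to $g_r$ changes $\Delta U$ by $\frac n2 (\tr k) r^n +
O(r^{n+1})$, and $\tr k=0$ by Proposition \ref{formal}. The same arguments
apply to $p_\emptyset(u) = b_n \Delta \tilde u$.

Finally, $w_\emptyset$ is a polynomial in $K$ without constant term. Its linear
term is a multiple of $\scal(g_+) + n(n+1) = O(r^{n+1})$. Since $K=O(r^2)$ is
determined modulo $r^n$, the other terms are determined modulo $r^{n+2}$. The
coefficients of $L_\emptyset$ are determined modulo $r^n$, and
$w_\emptyset=O(r)$. Hence $L_\emptyset w_\emptyset$ is determined modulo
$r^{n+1}$ by the data in Proposition \ref{formal}.
\end{proof}

\subsection{The flat model}\label{flat}

The construction is local, so we may apply it to a Euclidean metric and
hyperplanes $H_i$. Let $\Delta_I$ be the Euclidean Laplacian of $M_I$. For $i
\in I$, let $\partial_{I,i}$ be the derivative along the outward unit normal of
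$M_I$ inside $M_{I \setminus i}$. We suppress restrictions to faces.

\begin{prop}\label{flat-rec} In the flat model, define functions $\phi_{I,j}$
on $M_I$, for $0 \le j < \ell$, by $\phi_{I,-1}=0$, $\phi_{I,0} = b_\ell
\gamma_I u$ and
\begin{equation}\label{phi}
   j(\ell-j) \phi_{I,j} = \Delta_I \phi_{I,j-2} - \sum_{i \in I} \partial_{I,i} \phi_{I \setminus i,j-1},
   \quad 0<j<\ell.
\end{equation}
Then, for $\ell \ge 1$,
\begin{equation}\label{P-flat}
   P_I u = \Delta_I \phi_{I,\ell-2} - \sum_{i \in I} \partial_{I,i} \phi_{I \setminus i,\ell-1}.
\end{equation}
\end{prop}

\begin{proof} We use the filling $g_r=g$, $y_i=x_i$, $U=\log r$. The angles are
constant. Hence the part of $V_I$ which is linear in $\tilde u$ is the gradient
of $\phi_I = b_\ell \gamma_I \tilde u + T_I p_I(u)$. This function equals
$b_\ell \gamma_I u$ at $r=0$. The linear part of \eqref{Lq} reads
$$
   \big( (r\partial_r)^2 - \ell r\partial_r + r^2 \Delta_I \big) \phi_I
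   - r \sum_{i \in I} \partial_{I,i} \phi_{I \setminus i} = r^\ell P_I u + O(r^{\ell+1}).
$$
Comparing Taylor coefficients in $r$ gives \eqref{phi} and \eqref{P-flat}.
\end{proof}

\begin{cor}\label{order} In the flat model, for even $\ell \ge 2$, we have $P_I
= \kappa_\ell \gamma_I (-\Delta_I)^{\ell/2}$ up to terms with normal
derivatives. For odd $\ell<n$, the operator $P_I$ is non-zero.
\end{cor}

\begin{proof} Let $\ell=2m$. If we discard normal derivatives, Proposition
\ref{flat-rec} gives
$$
   P_I = b_{2m} \gamma_I \prod_{j=1}^{m-1} \frac{1}{4j(m-j)} \, \Delta_I^m
   = \kappa_{2m} \gamma_I (-\Delta_I)^m.
$$
Now let $\ell<n$ be odd, so that $\phi_{I,0}=0$. We discard all terms with at
least two derivatives normal to $M_I$. By \eqref{phi}, $\partial_{I,i}\phi_{I
\setminus i,2j}$ then is a positive multiple of $b_{\ell+1} \gamma_{I \setminus
i} \partial_{I,i} \Delta_I^j u$, and the factor does not depend on $i$. Since
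$j(\ell-j)>0$ in \eqref{phi}, there is no cancellation, and $P_I$ is a negative
multiple of
$$
   b_{\ell+1} \sum_{i \in I} \gamma_{I \setminus i} \, \partial_{I,i} \, \Delta_I^{(\ell-1)/2}.
$$
This is non-zero, because $b_{\ell+1} \ne 0$, the angles are positive and the
vectors $\partial_{I,i}$ are linearly independent.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

By Proposition \ref{natural}, we may compute the quantities for $\hat g$ from
the filling in Lemma \ref{change}. Then $L_I$, $w_I$ and $p_I(u)$ are
unchanged, while $q_I$ is replaced by $q_I + p_I(\sigma)$. Passing from $r$ to
$\hat r$ multiplies $[\,\cdot\,]_\ell$ by $e^{-\ell\sigma}$. This proves (1).

Since only the gradient of $U$ enters Definition \ref{recursion}, we have $P_I1
= 0$. Thus all three quantities are multiplied by $e^{-\ell\sigma}$ if $\sigma$
is constant. Combining this with dilations of adapted coordinates shows that
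each monomial in Proposition \ref{natural} contains $\ell$ derivatives. So the
quantities are natural of weight $\ell$.

Part (2) follows by adding the two identities in Proposition \ref{totals} and
applying Theorem \ref{residue}.

Since $P_I$ has weight $\ell$, its order is at most $\ell$, and its terms of
order $\ell$ contain no derivatives of $g$. They can be read off from the flat
model. Hence (4) follows from Corollary \ref{order}.

It remains to prove (3). Vertices were treated in Lemma \ref{vanishing}. For
odd $n$, we have $c_n=0$, and $f_\emptyset=0$ for reasons of degree. Let $n$ be
even. By \cite[Theorem 3.1]{FG-Q}, the equation $\Delta U' = -n +
O(r^{n+1}\log r)$ has a solution $U' = U + Br^n \log r$ with $U$ as in
Definition \ref{filling} and $B$ smooth, and $B|_{r=0}$ is a universal multiple
of $Q$. Since $\Delta (Br^n\log r) = nBr^n + O(r^{n+1}\log r)$, formula
\eqref{q-top} shows that $Q_\emptyset = -c_n B|_{r=0}$ is a universal multiple
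of $Q$. By \eqref{branson} and \eqref{laws}, $P_\emptyset$ is the same multiple
of $P$. By Corollary \ref{order}, the factor is $\kappa_n$. \hfill $\square$

\subsection{Examples}\label{examples}

We evaluate Proposition \ref{flat-rec} on a Euclidean wedge with dihedral angle
$\vartheta$. The results are the principal parts of the operators for general
metrics. We write $\partial_{\nu_i}$ for the outward normal derivative of
$H_i$, and $\partial_{\mu_i}$ for the outward normal derivative of the corner
inside $H_i$.

\begin{example}\label{ex4} Let $n=4$. Then
$$
   \phi_{\emptyset,0} = \frac{u}{2\pi^2}, \quad \phi_{\emptyset,2} = \frac{\Delta u}{8\pi^2}, \quad
   \phi_{i,1} = -\frac{\partial_{\nu_i} u}{4\pi^2}, \quad
   \phi_{12,0} = \frac{\vartheta-\pi}{4\pi^2} u.
$$
Hence
\begin{align*}
   4\pi^2 P_i & = -\tfrac12 \partial_{\nu_i} \Delta - \Delta_i \partial_{\nu_i}, \\
   4\pi^2 P_{12} & = (\vartheta-\pi) \Delta_{12} + \partial_{\mu_1} \partial_{\nu_1} + \partial_{\mu_2} \partial_{\nu_2}.
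\end{align*}
These are the principal parts of the operators in \cite{CQ} and \cite{McKeown}.
\end{example}

\begin{example}\label{ex6} Let $n=6$. Then $\pi^3 \phi_{\emptyset,j}$ equals
$-u$, $-\frac18 \Delta u$ and $-\frac1{64}\Delta^2 u$ for $j=0,2,4$, and
$$
   \pi^3 \phi_{i,1} = \tfrac14 \partial_{\nu_i} u, \qquad
   \pi^3 \phi_{i,3} = \tfrac1{48} (\Delta + 2\Delta_i) \partial_{\nu_i} u.
$$
We obtain
\begin{align*}
   64\pi^3 P_i & = \big( \Delta^2 + \tfrac43 \Delta_i \Delta + \tfrac83 \Delta_i^2 \big) \partial_{\nu_i}, \\
   48\pi^3 P_{12} & = 3(\pi-\vartheta) \Delta_{12}^2
   - \sum_{i=1}^2 (\Delta + 2\Delta_i + 3\Delta_{12}) \partial_{\mu_i} \partial_{\nu_i}.
\end{align*}
The first operator is a multiple of the flat fifth-order boundary operator in
\cite{CL}. The second is the corner operator in dimension six.
\end{example}

\begin{example} On edges ($\ell=1$), the operator $P_I$ has order one and
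annihilates constants. So it coincides with its principal part. For all $n$ and
all metrics,
$$
   P_I = \frac{1}{2\pi} \sum_{i \in I} \gamma_{I \setminus i} \, \partial_{I,i}.
$$
\end{example}

\section{Applications}\label{applications}

In this section, we evaluate the $Q$-curvatures for Einstein metrics and
minimal boundary hypersurfaces.

\subsection{Einstein manifolds with minimal boundary hypersurfaces}\label{ein}

Assume that $\Ric(g) = (n-1)\lambda g$ and that the $H_i$ are minimal. Then the
warped product
\begin{equation}\label{warped}
   g_+ = r^{-2} \big( dr^2 + (1-\lambda r^2/4)^2 g \big)
\end{equation}
is Einstein \cite{FG-book}, the walls $H_i \times [0,r_0]$ are minimal, and (F3)
has a solution $U$ which depends only on $r$. These data form a filling.

\begin{proof}[Proof of Theorem \ref{einstein}] For this filling, the angles do
not depend on $r$. The density of $Y_I$ is $r^{-\ell-1}(1-\lambda r^2/4)^\ell
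\, dr \, d\vol_{M_I}$. For $\ell=2m$, we get
$$
   c_\ell \Res_I \gamma_I = \frac{m!}{\pi^m} \binom{2m}{m} \Big(\frac{\lambda}{4}\Big)^m \int_{M_I} \gamma_I
   = \frac{2\lambda^m}{\vol(S^{2m})} \int_{M_I} \gamma_I.
$$
Now combine Proposition \ref{totals} with \eqref{GB}.
\end{proof}

We also need a pointwise version in codimensions zero and one.

\begin{lem}\label{pointwise} Let $n$ be even. On any open set on which the
above assumptions hold, we have $Q_\emptyset = 2\lambda^{n/2}/\vol(S^n)$ and
$Q_{\{i\}}=0$.
\end{lem}

\begin{proof} The function $q_\emptyset$ depends only on $r$. Hence
$V_\emptyset$ is a function of $r$ times $E_0$, and it is tangent to the walls.
Since $c_{n-1}=0$, it follows that $q_{\{i\}}=0$. Next, multiply \eqref{Lq} for
$I=\emptyset$ by $r^{-n-1}(1-\lambda r^2/4)^n$. The divergence term becomes the
derivative of a Laurent series in $r$. The coefficient of $r^{-1}$ therefore
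gives $Q_\emptyset = c_n \binom{n}{n/2} (-\lambda/4)^{n/2}$, which is the
asserted value.
\end{proof}

\subsection{Renormalized volumes}\label{renvol}

We first make the assumptions of Theorem \ref{volume} precise. $Z$ is the
interior of a compact manifold $\bar Z$ with boundary, and $\bar g = x^2g$ is
smooth on $\bar Z$. We choose the defining function $x$ so that $\bar g = dx^2
+ h_x$ near the boundary. Since $g$ is Einstein and $n$ is even,
\begin{equation}\label{h-exp}
   h_x = h_x^{ev} + x^{n-1} k + O(x^n), \qquad \tr_{h_0} k = 0,
\end{equation}
where $h_x^{ev}$ is an even polynomial in $x$ \cite[Section 2]{Graham}. In this
subsection, estimates refer to ordinary coordinates on $\bar Z$.

The compact region $D \subset \bar Z$ is bounded by a domain $D_\infty \subset
\partial \bar Z$ and an embedded minimal hypersurface $\Sigma$. They have the
common smooth boundary $\Gamma$. Let $z$ be the signed distance from $\Gamma$
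in $(\partial \bar Z,h_0)$. We assume that, near $\Gamma$, the hypersurface
$\Sigma$ is a graph
\begin{equation}\label{u-exp}
   z = u(y,x) = u^{ev}(y,x) + O(x^n |\log x|), \quad y \in \Gamma.
\end{equation}
Here $u^{ev}$ is an even polynomial in $x$, and the estimate of the remainder
persists under $x\partial_x$ and $\partial_y$. This is the expansion of Graham
and Witten \cite{GrW}; it holds whenever $u$ is polyhomogeneous. The
renormalized volume $V(D)$ is the constant term in the expansion of $\vol_g(D
\cap \{x \ge \eps\})$ as $\eps \to 0$. The existence of this expansion will
also follow from the proof.

We shall use two observations.
\begin{itemize}
\item[(a)] Consider a polynomial in the derivatives of $h_x$ of weight $j \ge
1$ which is invariant under changes of coordinates on $\partial \bar Z$. It
contains $\partial_x^j h_x$ only through a constant multiple of $\tr_{h_x}
\partial_x^j h_x$. Indeed, the weight forces this term to be linear, with
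coefficients which depend only on $h_x$.
\item[(b)] The coordinates $(\pm(z-u),y,x)$ are adapted to $\Sigma$. In these
coordinates, the components of $\bar g$ differ by $O(x^{n-1}|\log x|)$ from
those for the even data $(h^{ev},u^{ev})$. Each derivative costs at most one
power of $x$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{volume}] We divide the argument into three
steps. Unless stated otherwise, curvatures, operators and integrals refer to
$\bar g$.

{\em Step 1.} We claim that
\begin{equation}\label{doubled}
   \chi(D) - \frac14 \chi(\Gamma) = \int_D (Q_\emptyset + W_\emptyset) + \int_\Sigma (Q_\Sigma + W_\Sigma).
\end{equation}
Choose a smooth function $\psi$ which vanishes near $0$ and equals $1$ on
$[1,\infty)$. For small $\delta>0$, replace $h$ and $u$ by
$$
   h^\delta = h^{ev} + \psi(x/\delta)(h-h^{ev}), \qquad u^\delta = u^{ev} + \psi(x/\delta)(u-u^{ev}).
$$
The new data are even near $x=0$. Hence the double of the new region along
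$D_\infty$ is a smooth compact Riemannian manifold with smooth boundary. Since
$D_\infty$ has odd dimension, the Euler characteristic of the double is
$$
   2\chi(D) - \chi(D_\infty) = 2\chi(D) - \tfrac12 \chi(\Gamma).
$$
By Theorem \ref{main}, the identity \eqref{doubled} holds for the new data.

Now let $\delta \to 0$. All derivatives of $h^\delta$ of order at most $n$ are
uniformly bounded, with the exception of $\partial_x^n h^\delta$. By
\eqref{h-exp}, the unbounded part of the latter is $k$ times a function of size
$\delta^{-1}$ which is supported in $x \le \delta$. Its trace is uniformly
bounded. By (a), $Q_\emptyset$ and $W_\emptyset$ are uniformly bounded. The
estimates in (b) hold uniformly in $\delta$. Since $Q_\Sigma$ and $W_\Sigma$
have weight $n-1$, they are uniformly $O(1+|\log x|)$. Dominated convergence
proves \eqref{doubled} and the absolute convergence of all four integrals. The
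integrals of $W_\emptyset$ and $W_\Sigma$ are the same for $g$ and $\bar g$.

{\em Step 2.} Choose a smooth function $\varphi$ which vanishes near $0$ and
equals $\log t$ for $t \ge 1$. Set $\sigma_\eps = -\log \eps -
\varphi(x/\eps)$. This function is constant near $x=0$. Hence \eqref{green},
applied to $D \cap \{x \ge \delta\}$ for small $\delta$, gives
$$
   \int_D P_\emptyset \sigma_\eps + \int_\Sigma P_\Sigma \sigma_\eps = 0.
$$
On $\{x \ge \eps\}$ we have $e^{2\sigma_\eps} \bar g = g$. There we evaluate
$Q_\emptyset + P_\emptyset\sigma_\eps$ and $Q_\Sigma + P_\Sigma\sigma_\eps$ by
\eqref{laws} and Lemma \ref{pointwise}. We find
\begin{equation}\label{cut}
   \int_D Q_\emptyset + \int_\Sigma Q_\Sigma
   = \frac{2(-1)^{n/2}}{\vol(S^n)} \vol_g (D \cap \{x \ge \eps\}) - F(\eps) + o(1),
\end{equation}
where
$$
   F(\eps) = \int_{D \cap \{x \le \eps\}} P_\emptyset \big(\varphi(x/\eps)\big)
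   + \int_{\Sigma \cap \{x \le \eps\}} P_\Sigma \big(\varphi(x/\eps)\big).
$$

{\em Step 3.} We show that $F(\eps)$ is an odd polynomial in $\eps^{-1}$, up to
$o(1)$. On functions of $x$, both operators have the form $\sum_{j \ge 1}
\alpha_j \partial_x^j$. Integrating the coefficients over the level sets of $x$
in $D$ and in $\Sigma$, we obtain
$$
   F(\eps) = \sum_{j=1}^n \eps^{-j} \int_0^\eps a_j(x) \varphi^{(j)}(x/\eps) \, dx.
$$
Let $a_j^{ev}$ be the corresponding functions for the even data. They are smooth
for small $|x|$. The reflection $x \mapsto -x$ is a symmetry of these data, so
that $a_j^{ev}(-x) = (-1)^j a_j^{ev}(x)$. We claim that
\begin{equation}\label{a-est}
   a_j - a_j^{ev} = O(x^j |\log x|).
\end{equation}
For $P_\emptyset$, the coefficient $\alpha_n$ is constant, and $\alpha_j$ has
weight $n-j$. By (a) and \eqref{h-exp}, passing to the even data changes
$\alpha_j$ by $O(x^j)$. The density changes by $O(x^n)$, because $\tr k=0$. The
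level set changes by a set of measure $O(x^n|\log x|)$. For $P_\Sigma$, we have
$j \le n-1$, and $\alpha_j$ contains $n-1-j$ derivatives of the metric in the
coordinates of (b). Hence $\alpha_j$ and the density change by $O(x^j|\log
x|)$. This proves \eqref{a-est}.

Thus $a_j$ is a linear combination of the powers $x^{j-2}, x^{j-4}, \dots$ with
non-negative exponents, up to $O(x^j|\log x|)$. The power $x^{j-2s}$ contributes
a multiple of $\eps^{1-2s}$ to $F(\eps)$. The remainder contributes
$O(\eps|\log\eps|)$.

Taking constant terms in \eqref{cut} and inserting the result into
\eqref{doubled} proves \eqref{GB-volume}.
\end{proof}

All terms of \eqref{GB-volume} other than $V(D)$ are independent of $x$. This
gives the following consequence.

\begin{cor} In all even dimensions $n \ge 4$, the renormalized volume $V(D)$ of
a minimally bounded region does not depend on the choice of the metric $h_0$ in
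the conformal infinity.
\end{cor}

\begin{thebibliography}{99}

\bibitem{Alexakis} S.~Alexakis, {\em The decomposition of global conformal
invariants}, Annals of Mathematics Studies 182, Princeton University Press, 2012.

\bibitem{AW} C.~B.~Allendoerfer and A.~Weil, {\em The Gauss-Bonnet theorem for
Riemannian polyhedra}, Trans. Amer. Math. Soc. 53 (1943), 101--129.

\bibitem{Anderson} M.~T.~Anderson, {\em $L^2$ curvature and volume
renormalization of AHE metrics on 4-manifolds}, Math. Res. Lett. 8 (2001),
171--188.

\bibitem{BST} M.~Ba\~nados, A.~Schwimmer and S.~Theisen, {\em Chern-Simons
gravity and holographic anomalies}, J. High Energy Phys. 05 (2004), 039.

\bibitem{Branson} T.~P.~Branson, {\em Sharp inequalities, the functional
determinant, and the complementary series}, Trans. Amer. Math. Soc. 347 (1995),
3671--3742.

\bibitem{CKLTY1} J.~S.~Case, A.~Khaitan, Y.-J.~Lin, A.~J.~Tyrrell and W.~Yuan,
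{\em Computing renormalized curvature integrals on Poincar\'e-Einstein
manifolds}, arXiv:2404.11319.

\bibitem{CKLTY2} J.~S.~Case, A.~Khaitan, Y.-J.~Lin, A.~J.~Tyrrell and W.~Yuan,
{\em Local and global conformal invariants of submanifolds}, arXiv:2604.08372.

\bibitem{CLMNY} J.~S.~Case, Y.-J.~Lin, S.~E.~McKeown, C.~B.~Ndiaye and P.~Yang,
{\em A fourth-order Cherrier-Escobar problem with prescribed corner behavior on
the half-ball}, arXiv:2401.00937.

\bibitem{CL} J.~S.~Case and W.~Luo, {\em Boundary operators associated with the
sixth-order GJMS operator}, Int. Math. Res. Not. IMRN (2021).

\bibitem{CQ} S.-Y.~A.~Chang and J.~Qing, {\em The zeta functional determinants
on manifolds with boundary. I. The formula}, J. Funct. Anal. 147 (1997),
327--362.

\bibitem{CQY} S.-Y.~A.~Chang, J.~Qing and P.~Yang, {\em On the renormalized
volumes for conformally compact Einstein manifolds}, arXiv:math/0512376.

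\bibitem{FG-Q} C.~Fefferman and C.~R.~Graham, {\em $Q$-curvature and Poincar\'e
metrics}, Math. Res. Lett. 9 (2002), 139--151.

\bibitem{FG-book} C.~Fefferman and C.~R.~Graham, {\em The ambient metric},
Annals of Mathematics Studies 178, Princeton University Press, 2012.

\bibitem{GP} A.~R.~Gover and L.~J.~Peterson, {\em Conformal boundary operators,
$T$-curvatures, and conformal fractional Laplacians of odd order}, Pacific J.
Math. 311 (2021); arXiv:1802.08366.

\bibitem{GW-calc} A.~R.~Gover and A.~Waldron, {\em Boundary calculus for
conformally compact manifolds}, Indiana Univ. Math. J. 63 (2014), 119--163.

\bibitem{GW-vol} A.~R.~Gover and A.~Waldron, {\em Renormalized volumes with
boundary}, Commun. Contemp. Math. 21 (2019); arXiv:1611.08345.

\bibitem{Graham} C.~R.~Graham, {\em Volume and area renormalizations for
conformally compact Einstein metrics}, Rend. Circ. Mat. Palermo (2) Suppl. 63
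(2000), 31--42.

\bibitem{GJMS} C.~R.~Graham, R.~Jenne, L.~J.~Mason and G.~A.~J.~Sparling, {\em
Conformally invariant powers of the Laplacian. I. Existence}, J. London Math.
Soc. (2) 46 (1992), 557--565.

\bibitem{GrW} C.~R.~Graham and E.~Witten, {\em Conformal anomaly of submanifold
observables in AdS/CFT correspondence}, Nuclear Phys. B 546 (1999), 52--64.

\bibitem{GMT} M.~J.~Gursky, S.~E.~McKeown and A.~J.~Tyrrell, {\em Renormalized
volume of minimally bounded regions in asymptotically hyperbolic Einstein
spaces}, arXiv:2101.11755.

\bibitem{MQ} V.~Mathai and D.~Quillen, {\em Superconnections, Thom classes, and
equivariant differential forms}, Topology 25 (1986), 85--110.

\bibitem{McKeown} S.~E.~McKeown, {\em Extrinsic curvature and conformal
Gauss-Bonnet for four-manifolds with corner}, Pacific J. Math. 314 (2021);
arXiv:2010.07502.

\end{thebibliography}

\end{document}
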